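\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{prob}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\BG}{B\overline{\Gamma}_1}
\newcommand{\gv}{\mathrm{gv}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\dil}{\mathrm{dil}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Diff}{\mathrm{Diff}}
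\newcommand{\Ext}{\mathrm{Ext}}

\title{Families of diffeomorphisms, the plus construction, and a section of the Godbillon--Vey class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Godbillon--Vey class defines a map from the classifying space of cooriented smooth foliations of codimension one to $K(\R,3)$. We show that this map has a section up to homotopy.

This solves Morita's problem on the surjectivity of the discontinuous invariants in all degrees. It also implies that every real cohomology class of degree three on a closed connected manifold with vanishing Euler characteristic is the Godbillon--Vey class of a foliation.

The proof treats the Godbillon--Vey class as a regulator on the $K$-theory of groups of families of small diffeomorphisms. In this $K$-theory one can sum infinite series, and this forces the obstructions to vanish.
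\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In this paper we study the map
$$\gv:\BG\to K(\R,3)$$
which classifies the Godbillon--Vey class. Here $\BG$ is Haefliger's classifying space for cooriented $C^\infty$-foliations of codimension one, and $\R$ is a discrete group. The reduced integral homology of $K(\R,3)$ consists of the groups $\Lambda^k_\Q\R$ in the degrees $3k$. We therefore get homomorphisms
$$\gv_k:H_{3k}(\BG;\Z)\to\Lambda^k_\Q\R\ ,\qquad k\ge1\ .$$
Morita \cite{Mor85} introduced them under the name of discontinuous invariants and raised the problem of their surjectivity. For example, if the Godbillon--Vey class of a foliation of $(S^3)^k$ has the periods $s_1,\dots,s_k$, then its invariant is $s_1\wedge\dots\wedge s_k$.

\bigskip

The surjectivity of $\gv_1$ is Thurston's theorem \cite{Thu72}. Tsuboi \cite{Tsu84} showed that $\gv_1$ splits. Kitano, Mitsumatsu and Morita \cite{KMM26} recently lifted this splitting to real analytic foliations. We know of no published proof of surjectivity for any $k\ge2$. For piecewise linear foliations the analogous statement is false: on $S^3\times S^3$ the two periods of the discrete Godbillon--Vey class are rationally dependent \cite{Tsu92b}.

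We prove the following.

\begin{theorem}\label{main}
There exists a map $s:K(\R,3)\to\BG$ such that $\gv\circ s$ is homotopic to the identity. In particular, $\gv_k$ is split surjective for every $k\ge1$.
\end{theorem}

By Thurston's existence theorem it follows that nothing restricts the Godbillon--Vey class of a foliation on a given closed manifold, even if the homotopy class of the tangent field is prescribed. See Corollary \ref{realize}.

\bigskip

Our setting resembles that of Bunke \cite{Bun15}. He reads a family of flat bundles as a class in the algebraic $K$-theory of the functions on the parameter space. Secondary invariants then become values of a regulator, which is a map of presheaves. We consider flat bundles with fibre $\R$. Our parameter spaces are sets with a weight function, and the holonomy is required to approach the identity rapidly as the weight grows. The proof has three parts.
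\begin{enumerate}
\item For the group $G$ of small diffeomorphisms with small support, the $K$-theory presheaf is complete, i.e., it admits infinite sums (Proposition \ref{complete}).
\item Complete presheaves do not see the higher exterior powers of the real numbers (Proposition \ref{extV}).
\item With suitable coefficients, the $K$-theory of the group $P$ of small periodic diffeomorphisms is the sum of two copies of the $K$-theory of $G$, one of them shifted in degree (Theorem \ref{periodic}).
\end{enumerate}
The section is then built cell by cell in the $K$-theory of $P$.

\bigskip

Several ingredients are borrowed. Infinite repetition and the rolling up of diffeomorphisms go back to Mather \cite{Mat71}, \cite{Mat73}. Limits of foliations were related to the Godbillon--Vey invariant by Tsuboi \cite{Tsu92a}. Our notion of completeness imitates the characterization of solid abelian groups by the invertibility of $1-\mathrm{shift}$, due to Clausen and Scholze \cite{CS}. The class in Subsection \ref{triangle} is a version for families of the cycles of Thurston and Tsuboi, see \cite{Tsu84}, \cite{KMM26}.

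\bigskip

Section \ref{basic} fixes notation and collects standard facts. Section \ref{compl} contains the homological algebra. In Section \ref{small} we introduce the groups and analyse $G$, and Section \ref{persec} is devoted to $P$. We complete the proof of Theorem \ref{main} in Section \ref{section} and draw some consequences in Section \ref{conseq}.

\section{Basic notions}\label{basic}

\subsection{The Godbillon--Vey cocycle}\label{cocycle}

We recall the Bott--Thurston formulas and two facts about $PSL_2(\R)$.

\bigskip

All groups are discrete, and $T_x$ denotes the translation of $\R$ by $x$. The space $\BG$ is simply connected \cite{Hae71}. The universal flat bundle with fibre $\R$ gives a map $B\Diff_+(\R)\to\BG$. For $f,g\in\Diff_+(\R)$ we set
$$\omega(f,g):=\log(f'\circ g)\,d\log g'\ .$$
This is a two-cocycle with values in one-forms. It vanishes if $f$ or $g$ is a translation. The pull-back of the Godbillon--Vey class is represented by
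$$\gv(f,g,h):=\int_1^{h(1)}\omega(f,g)\ ,$$
up to a non-zero factor which we absorb into the normalization \cite{Bot78}, \cite{MT79}.

On compactly supported diffeomorphisms we have the two-cocycle $\beta:=\int_\R\omega$. On the centralizer of $T_d$ we have the two-cocycle $\beta_d:=\int_0^d\omega$. For a two-dimensional homology class $u$ of this centralizer the shuffle formula gives
\begin{equation}\label{shuffle}
\gv(u\times T_d)=\beta_d(u)\ .
\end{equation}

Let $\tilde S$ be the universal covering group of $PSL_2(\R)$, and let $o$ be a point of the hyperbolic plane. We write $R(A,\theta)\in\tilde S$ for the rotation about $A$ by the angle $\theta\in\R$. For $d>0$ the action on the circle at infinity lifts to an action $\rho_d$ on $\R$ with $\rho_d(R(o,\theta))=T_{\theta d/2\pi}$. If $g$ stays in a compact subset of $\tilde S$ and $d\le1$, then
\begin{equation}\label{moebius}
\|\rho_d(g)-\id\|_{C^r}\le C_r\big(d+d^{-r}\,\mathrm{dist}(go,o)\big)\ .
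\end{equation}
If a triangle has the suitably ordered vertices $A_1,A_2,A_3$ and the angles $\alpha_1,\alpha_2,\alpha_3$, then
\begin{equation}\label{tri}
R(A_1,2\alpha_1)R(A_2,2\alpha_2)R(A_3,2\alpha_3)=R(o,2\pi)\ .
\end{equation}
In $PSL_2(\R)$ one sees this by writing each factor as a product of two reflections in the sides. The lift is determined by shrinking the triangle to a point.

The cocycle $\rho_d^*\beta_d$ does not depend on $d$. It descends to $PSL_2(\R)$, where it represents a non-zero multiple of the real Euler class \cite{Bot78}. On $\tilde S$ it is therefore the coboundary of a function $F$. This function is additive on the rotations about $o$. It does not vanish on $R(o,2\pi)$, since otherwise it would descend to $PSL_2(\R)$. Hence
\begin{equation}\label{Fnonzero}
F(R(o,\theta))\ne0\qquad\text{for }\theta\in\pi\Q\setminus\{0\}\ .
\end{equation}

\subsection{Weighted sets}

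We introduce the category of parameter spaces. We use the language of $\infty$-categories, and $\nat$ contains $0$.

\begin{ddd}
A weighted set is a non-empty set $I$, of cardinality at most that of $\R$, together with a function $w:I\to\nat$. A morphism of degree $c\in\nat$ is a map $f$ with $w\circ f=w+c$. We let $\cW$ be the resulting category and $\cW_0\subset\cW$ the subcategory of morphisms of degree zero.
\end{ddd}

The set $\nat$ with $w=\id$ is final in $\cW_0$. For a presheaf $Z$ on $\cW$ we let $\sigma$ be the endomorphism of $Z(\nat)$ induced by $n\mapsto n+1$.

Let $I[1]$ be the set $I$ with the weight $w+1$. The category $\cW$ is the Grothendieck construction of the action of the free monoid on one generator on $\cW_0$ by $I\mapsto I[1]$. So a presheaf on $\cW$ is a presheaf $Z$ on $\cW_0$ with a natural map $Z(I[1])\to Z(I)$. We call it stationary if this map is an equivalence.

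For presheaves of pointed spaces we write $[C,Z]$ and $[C,Z]_0$ for the homotopy classes of maps over $\cW$ and over $\cW_0$. If $C$ and $Z$ are stationary, then a map $\phi$ over $\cW_0$ gives a new map $\sigma\phi$ with the components $\phi_{I[1]}$. The mapping space over $\cW$ is the homotopy equalizer of $\id$ and $\sigma$. If $C$ is a suspension, then we get an exact sequence
\begin{equation}\label{wang}
[\Sigma C,Z]_0\xrightarrow{1-\sigma}[\Sigma C,Z]_0\to[C,Z]\to[C,Z]_0\xrightarrow{1-\sigma}[C,Z]_0\ .
\end{equation}

\subsection{Moore spaces}

We describe a functorial cell decomposition of $K(W,3)$ for a $\Q$-vector space $W$. From now on exterior powers are taken over $\Q$.

\bigskip

We use Quillen's equivalence between the homotopy theories of simply connected rational spaces and of connected differential graded Lie algebras \cite{Qui69}. For $n\ge2$ the free Lie algebra on $W$ in degree $n-1$ gives a functorial Moore space $\bM(W,n)$ with $\Sigma\bM(W,n)\simeq\bM(W,n+1)$. This functor sends direct sums to wedges. Consequently, homotopy classes of maps out of $\bM(W,n)$ form an abelian group which depends additively on linear maps in $W$. The same holds for presheaves.

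The cobar construction of the exterior coalgebra on $W$ in degree three is a model of $K(W,3)$. It is free on the generators $\Lambda^kW$ in the degrees $3k-1$. Filtering by $k$ we get functors $Z_k$ with $Z_1(W)=\bM(W,3)$ and $\mathrm{colim}_kZ_k(W)\simeq K(W,3)$, and natural cofibre sequences
\begin{equation}\label{cells}
\bM(\Lambda^kW,3k-1)\to Z_{k-1}(W)\to Z_k(W)\ ,\qquad k\ge2\ .
\end{equation}

For a presheaf $\Phi$ of $\Q$-vector spaces and a presheaf $M$ of abelian groups we have
\begin{equation}\label{cohom}
[\bM(\Phi,n),K(M,j)]\cong\Ext^{j-n}(\Phi,M)\ .
\end{equation}
Here and below $\Ext$ is taken in abelian presheaves on $\cW$. Postnikov towers of presheaves of simply connected spaces are principal and converge objectwise. So the usual obstruction theory applies.

\subsection{The $K$-theory of perfect groups}

We collect the formal properties of the plus construction.

\begin{ddd}
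For a perfect group $H$, or a presheaf of such groups, we set $\bK(H):=BH^+$ and $K_n(H):=\pi_n\bK(H)$.
\end{ddd}

\begin{lem}\label{formal}
The following assertions hold for the functors $K_n$ on perfect groups, and for the functors $[\bM(\Phi,n),\bK(-)]_0$ on presheaves of perfect groups on $\cW_0$.
\begin{enumerate}
\item If the images of $\phi,\psi:H\to H'$ commute, then $(\phi\cdot\psi)_*=\phi_*+\psi_*$.
\item Conjugation by an element of $H$, respectively of $H(\nat)$, induces the identity.
\item Let $H'\to H\to H''$ be an extension of perfect groups such that $H$ acts trivially on $H_*(H';\Z)$. Then $\bK(H')\to\bK(H)\to\bK(H'')$ is a fibre sequence, and so we have a long exact sequence.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion holds because $\bK$ preserves finite products. Conjugation by $t$ is naturally freely homotopic to the identity, and the base point runs through the loop $t$. This loop is contractible in $\bK(H)$, respectively in $\bK(H(\nat))$, which proves the second assertion. For the third, Zeeman's comparison theorem shows that the map from $\bK(H')$ to the homotopy fibre is a homology equivalence. Both spaces are simple.
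\end{proof}

\section{Complete presheaves}\label{compl}

\subsection{Basic structures}

We define completeness and give two criteria for the vanishing of $\Ext$-groups.

\bigskip

We give $I\times\nat$ the weight $w(i,l):=w(i)+l$. For an abelian presheaf $\Phi$ on $\cW$ we set $\Phi^\nat(I):=\Phi(I\times\nat)$. The morphisms $(i,l)\mapsto(i,l+1)$ and $i\mapsto(i,0)$ induce transformations
$$\nu:\Phi^\nat\to\Phi^\nat\ ,\qquad\iota:\Phi^\nat\to\Phi\ .$$

\begin{ddd}
An abelian presheaf $M$ is complete if it sends finite disjoint unions to products and $1-\nu$ is an automorphism of $M^\nat$. A presheaf $\Phi$ is negligible if $\Ext^*(\Phi,M)=0$ for all complete $M$.
\end{ddd}

Direct summands of negligible presheaves are negligible. If two terms of a short exact sequence are negligible, then so is the third. We call $\Phi$ locally zero if every section vanishes on the pieces of some finite partition.

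\begin{lem}\label{swindle}
Each of the following conditions implies that $\Phi$ is negligible.
\begin{enumerate}
\item $\Phi$ is locally zero.
\item There is a morphism $e:\Phi\to\Phi^\nat$ with $\nu e=e$ and $\iota e=\id$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $M$ be complete and $\xi\in\Ext^j(\Phi,M)$. We set $\Phi^\sharp(I):=\mathrm{colim}\prod_\alpha\Phi(I_\alpha)$, where the colimit runs over the finite partitions of $I$. This is an exact functor of $\Phi$. It comes with a natural map $\Phi\to\Phi^\sharp$, which is an isomorphism for $M$. So $\xi$ factorizes over $\Phi^\sharp$. In the first case $\Phi^\sharp=0$.

The functor $\Phi\mapsto\Phi^\nat$ is exact as well. In the second case we have $(1-\nu)\xi^\nat e=\xi^\nat(1-\nu)e=0$. Hence $\xi^\nat e=0$, and $\xi=\xi\iota e=\iota\xi^\nat e=0$.
\end{proof}

\subsection{Small real numbers}

We apply these criteria to families of real numbers.

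\begin{ddd}
For an integer $m\ge1$ we define the stationary presheaf
$$V_m(I):=\{s\in\R^I\mid\sup_i2^{mw(i)}|s_i|<\infty\}\ .$$
\end{ddd}

We have $V_{m+1}\subseteq V_m$. All these presheaves have the value $\R$ on a point.

\begin{prop}\label{extV}
For $k\ge2$ the presheaf $\Lambda^kV_m$ is negligible. If $M$ is complete, then $\Ext^*(V_m,M)$ is the cohomology of the complex
$$M(\nat)\xrightarrow{1-2^m\sigma}M(\nat)$$
in the degrees $0$ and $1$. In degree zero the identification is the evaluation at $(2^{-mw})_w\in V_m(\nat)$.
\end{prop}
\begin{proof}
Let $L\subset V_m$ be the subpresheaf $\Z[\frac12]\cdot2^{-mw}$. The free abelian presheaf represented by $\nat$ is projective and has the value $\Z[\sigma]$ on every $I$. The endomorphism $1-2^m\sigma$ of this presheaf is injective with cokernel $L$. So the displayed complex calculates $\Ext^*(L,M)$.

Let $V_m^f\subset V_m$ consist of those $s$ for which $2^{mw(i)}s_i$ takes finitely many values, all of them in $\Z[\frac12]$. Then $V_m^f/L$ is locally zero. For $s\in V_m(I)$ we let
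$$e(s)_{i,l}\in[0,2^{-m(w(i)+l)})$$
be the remainder of $s_i$ modulo $2^{-m(w(i)+l)}$. Then $e(s)\in V_m(I\times\nat)$, and $e$ preserves $V_m^f$. The defects of additivity, of naturality for a morphism of degree $c$, and of the equations $\nu e=e$ and $\iota e=\id$ are bounded integer multiples of $2^{-m(w+c')}$. Here $w$ is the weight of the index and $c'$ is a constant. So they belong to $V_m^f$. Thus $V_m/V_m^f$ satisfies the second condition of Lemma \ref{swindle}. It follows that $V_m/L$ is negligible, which proves the assertions about $V_m$.

We set $\bar V_m:=(V_m/V_m^f)\otimes\Q$ and $V':=V_m/(L\otimes\Q)$. Since $L$ has rank one, there is an exact sequence
$$0\to L\otimes\Lambda^{k-1}V'\to\Lambda^kV_m\to\Lambda^kV'\to0\ .$$
The outer terms surject onto $L\otimes\Lambda^{k-1}\bar V_m$ and $\Lambda^k\bar V_m$ with locally zero kernels. Multiplication gives an isomorphism $L\otimes\bar V_m\cong\bar V_{2m}$. For $k\ge2$ these two presheaves are therefore summands of $\bar V_{2m}\otimes\bar V_m^{\otimes(k-2)}$ and $\bar V_m^{\otimes k}$. The second condition of Lemma \ref{swindle} passes to tensor products.
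\end{proof}

\begin{ex}\label{fin}
For an abelian group $A$ let $A^\fin(I)\subseteq A^I$ be the group of families which vanish for large weights. The operators $\nu$ and $\sigma$ are locally nilpotent on this presheaf. So $A^\fin$ is complete, and
$$\Ext^*(\Lambda^kV_m,A^\fin)=0\qquad\text{for all }k\ge1\ .$$
In particular, a morphism from $V_m$ to $I\mapsto A^I/A^\fin(I)$ lifts uniquely to $I\mapsto A^I$. By restriction to points, the lift is given by applying one additive map $\R\to A$ to all components.
\end{ex}

\section{Small diffeomorphisms}\label{small}

\subsection{Construction}

We define the presheaves of groups used in the proof.

\bigskip

For $0<b<1$ we set
$$\delta_b(w):=2^{-\lceil w^b\rceil}\ .$$
Then $\delta_b(w+1)/\delta_b(w)\in\{1,\frac12\}$. For $c<b$ the quotient $\delta_c/\delta_b$ is an integer, and $\delta_b=O(\delta_c^r)$ for every $r$.

By a family of diffeomorphisms over $I$ we always mean a germ for $w\to\infty$. Thus $g_i$ is given for all $i$ of sufficiently large weight. Conditions and $O$-estimates refer to large weights and are uniform in $i$. Functions of the weight, like $\delta_b$, are evaluated at $w(i)$. A family in $\Diff_+(\R)$ has size $O(\delta_b)$ if $\|g_i-\id\|_{C^r}=O(\delta_b)$ for every $r$.

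\begin{ddd}
For $0<a<1$ let $D_a(I)$ be the group of families of size $O(\delta_b)$ for some $b>a$. We define subgroups by requiring that for some $b>a$:
\begin{itemize}
\item[$G_a(I)$:] the support is contained in $[-\delta_b,\delta_b]$;
\item[$P_a(I)$:] the family commutes with $T_{\delta_b}$;
\item[$E_a(I)$:] the family is the identity on $(-\infty,-\delta_b]$ and agrees with an element of $P_a(I)$ on $[\delta_b,\infty)$.
\end{itemize}
The group $E_a^-(I)$ is defined like $E_a(I)$ with the two half-lines interchanged.
\end{ddd}

These are stationary presheaves on $\cW$ which send finite disjoint unions to products. They grow as $a$ decreases, and $G_a=\bigcup_{b>a}G_b$.

Let $h$ have size $O(\delta_b)$, let $c<b$, and let $\chi$ be a fixed cut-off function. Then $x\mapsto x+\chi(x/\delta_c)(h(x)-x)$ is a family of size $O(\delta_c)$. This has two consequences. First, we get extensions
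\begin{equation}\label{extension}
G_a\to E_a\to P_a\ ,\qquad G_a\to E_a^-\to P_a\ .
\end{equation}
Second, for $b>a$ the conjugation by an element of $D_a(I)$ agrees on $G_b(I)$ with the conjugation by an element of $G_a(I)$. In particular $D_a(I)$ acts trivially on the homology of $G_a(I)$.

A period for $G_b$ is a function $d:\nat\to2^\Z$ with $\delta_b=O(d)$ and $d=O(\delta_c)$ for some $c>0$. For sufficiently small $a$ it gives homomorphisms $\per_d:G_b\to P_a$ and $\per_d^+:G_b\to E_a$ over $\cW_0$, namely
$$\per_d(g):=\prod_{j\in\Z}T_{jd}\,g\,T_{-jd}\ ,\qquad\per_d^+(g):=\prod_{j\ge0}T_{jd}\,g\,T_{-jd}\ .$$

\subsection{Perfectness}

We show that Lemma \ref{formal} applies to our groups.

\bigskip

We use Herman's theorem \cite{Her73}, \cite{Her79}, see also \cite{HT03}. Let $\gamma$ be a Diophantine number. Near the identity of the Fr\'echet group of $1$-periodic diffeomorphisms there is a smooth map $f\mapsto(\lambda,h)$, sending $\id$ to $(0,\id)$, such that $h$ is $1$-periodic and
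$$f=T_\lambda\,hT_\gamma h^{-1}T_\gamma^{-1}\ .$$
By smoothness, for every $r$ there are $r'$ and $C$ such that $|\lambda|+\|h-\id\|_{C^r}\le C\|f-\id\|_{C^{r'}}$ whenever the right-hand side is sufficiently small.

Let $P_a[d]$ denote the centralizer of $T_d$ in $P_a$.

\begin{lem}\label{herman}
Let $a<c<b$ and $d:=\delta_c$. Every $p\in P_a[d](I)$ of size $O(\delta_b)$ belongs to the commutator subgroup of $P_a[d](I)$.
\end{lem}
\begin{proof}
We rescale the period to $1$, apply Herman's theorem and scale back. This costs powers of $d$ in the estimates. We get $p=T_\lambda[h,T_{\gamma d}]$ with $h,T_{\gamma d}\in P_a[d](I)$ and $\lambda=O(\delta_b)$.

After splitting $I$ according to the sign of $\lambda$ it remains to treat $T_{|\lambda|}$. We take an equilateral triangle with vertex $o$ and area $\pi|\lambda|/d$, which is a point if $\lambda=0$. Its diameter is $O((\delta_b/d)^{1/2})$. We apply $\rho_d$ to \eqref{tri}. By \eqref{moebius} the factors belong to $P_a[d](I)$ and are conjugate in this group to the corresponding rotations about $o$. The area is $\pi-\alpha_1-\alpha_2-\alpha_3$. So $T_{|\lambda|}$ vanishes in the abelianization.
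\end{proof}

\begin{prop}
The groups $P_a(I)$, $G_a(I)$, $E_a(I)$ and $E_a^-(I)$ are perfect.
\end{prop}
\begin{proof}
For $P_a$ this follows from Lemma \ref{herman}. Let $g\in G_b(I)$ and $d:=\delta_c$ with $a<c<b$. On the preimage of $P_a[d](I)$ in $E_a(I)$ the formula $e\mapsto e^{-1}T_deT_{-d}$ defines a crossed homomorphism to $G_a(I)$. Since $D_a(I)$ acts trivially on homology, it induces a homomorphism
$$P_a[d](I)\to H_1(G_a(I))\ .$$
Using the lift $\per_d^+(g)$ we see that $\per_d(g)$ is sent to $-[g]$. So $[g]=0$ by Lemma \ref{herman}. The remaining cases follow from \eqref{extension}.
\end{proof}

\subsection{Completeness}

We show that the $K$-theory of $G_a$ admits infinite sums. We have to move the terms of a series relative to each other, which no small diffeomorphism can do. The next lemma replaces such a motion by a telescope.

\begin{lem}\label{move}
Let $c<b$ and let $n$ be large. Let $\alpha,\alpha'$ be affine maps of $\R$ with slopes in $[\frac12,2]$ and $\delta_c(n)\le|\alpha(0)-\alpha'(0)|\le1$. Let $J$ be the segment between $\alpha(0)$ and $\alpha'(0)$, enlarged by the factor $\frac32$ about its centre.

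Then there are a diffeomorphism $\theta$ supported in $J$ and an integer $N\ge2$ with the following properties. On $[-\delta_b(n),\delta_b(n)]$ the maps $\theta^j\alpha$, $0\le j\le N$, are affine with slopes in $[\frac12,2]$ and have disjoint images, and $\theta^N\alpha=\alpha'$ there. Furthermore
$$\|\theta-\id\|_{C^r}\le C_r\delta_b(n)\delta_c(n)^{-r}\ .$$
\end{lem}
\begin{proof}
The map $\alpha'\alpha^{-1}$ is the time-one map of an affine vector field $v$. If we rescale $J$ to the unit interval, then $v$ stays in a bounded set and $|v|$ is bounded below on the segment. We multiply $v$ by a fixed cut-off function which equals one near the segment. We let $\theta$ be the flow for the time $1/N$, where $N:=\lfloor\epsilon|J|/\delta_b(n)\rfloor$ and $\epsilon>0$ is a small absolute constant.
\end{proof}

For $g$ supported in $[-\delta_b(n),\delta_b(n)]$ we set $\psi(g):=\prod_{0<j<N}\theta^j\alpha g\alpha^{-1}\theta^{-j}$. This is a homomorphism in $g$, and $\|\psi(g)-\id\|_{C^r}\le C_r\|g-\id\|_{C^r}$. We have
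\begin{equation}\label{telescope}
\theta\,\big(\alpha g\alpha^{-1}\cdot\psi(g)\big)\,\theta^{-1}=\psi(g)\cdot\alpha'g\alpha'^{-1}\ .
\end{equation}
On both sides the two factors have disjoint supports.

\begin{kor}\label{affine}
Let $a<c<b$, and let $\lambda:\nat\to[\frac12,2]$ and $y=O(\delta_c)$ be functions of the weight. The conjugation by $x\mapsto\lambda x+y$ and the inclusion $G_b\to G_a$ induce the same map under the functors of Lemma \ref{formal}.
\end{kor}
\begin{proof}
On $G_b$ the conjugation by $T_y$ is the conjugation by an element of $G_a(\nat)$. So we may assume $y=\delta_c$. We apply Lemma \ref{formal} to \eqref{telescope} with $n=w$, $\alpha=\id$ and $\alpha'(x)=\lambda x+y$, and cancel $\psi_*$.
\end{proof}

\begin{prop}\label{complete}
The presheaves $K_n(G_a)$ are complete.
\end{prop}
\begin{proof}
We have $K_n(G_a(I))=\mathrm{colim}_{b>a}K_n(G_b(I))$. For $b>a$ it therefore suffices to find a homomorphism $U:G_b(I\times\nat)\to G_a(I\times\nat)$ such that $(1-\nu)U_*$ and $U_*(1-\nu)$ are both induced by the inclusion.

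We choose $a<c<c'<b$ and set $x_j:=2^{-j^c}$. For large $j$ we have $x_j-x_{j+1}\ge\delta_{c'}(j)$, and the ratio of consecutive gaps tends to one. We write $g^{[j]}$ for the conjugate of $g$ by $T_{x_j}$ and define
$$U(g)_{i,k}:=\prod_{l\ge k}g_{i,l}^{[w(i)+l]}\ .$$
The factors have disjoint supports and tend to the identity in every $C^r$-norm. So the product is smooth. It has size $O(\delta_b)$ and is supported in $[0,2x_{w(i)+k}]$.

Splitting off the first factor and using Corollary \ref{affine}, we see that $U_*-\nu U_*$ is induced by the inclusion. It remains to show that $\nu U_*=U_*\nu$. We have
$$(\nu Ug)_{i,k}=\prod_{l\ge k}g_{i,l+1}^{[w(i)+l+1]}\ ,\qquad(U\nu g)_{i,k}=\prod_{l\ge k}g_{i,l+1}^{[w(i)+l]}\ .$$
We split both products into two commuting homomorphisms according to the parity of $j:=w(i)+l$. We apply Lemma \ref{move}, with $c'$ and $j$ in place of $c$ and $n$, to $T_{x_{j+1}}$ and $T_{x_j}$. For a fixed parity the resulting intervals $J$ are disjoint. The product of the diffeomorphisms $\theta$ over all $j\ge w(i)+k$ of this parity is an element of $G_a(I\times\nat)$. The corresponding product of the $\psi(g_{i,l+1})$ is a homomorphism to this group. Now \eqref{telescope} and Lemma \ref{formal} give the assertion.
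\end{proof}

\subsection{The class of a hyperbolic triangle}\label{triangle}

We construct a sequence of small cycles, each of which is twice the next.

\bigskip

The cocycles $\beta$ and $\gv$ can be applied to families componentwise. They then take values in $\R^I/\R^\fin(I)$. Since $G_a$ is perfect and the action on its homology is trivial, the spectral sequence of the first extension in \eqref{extension} has a transgression $\tr:H_3(P_a(I))\to H_2(G_a(I))=K_2(G_a(I))$. The cochain $\int_{-\infty}^1\omega$ on $E_a$ restricts to $\beta$ on $G_a$. Its coboundary is the pull-back of $\gv$ from $P_a$. Hence, with a universal sign,
\begin{equation}\label{transgr}
\beta\circ\tr=\pm\gv\ .
\end{equation}

\begin{prop}\label{generator}
Let $a:=\frac14$. There exists $y\in K_2(G_a(\nat))$ such that $y=2\sigma y$ and $\beta(y)\ne0$.
\end{prop}
\begin{proof}
Let $\Pi$ be the group of germs of bounded sequences $(g_w)$ in $\tilde S$ with $\mathrm{dist}(g_wo,o)=O(2^{-w/2})$. Let $\Pi_o$ be the subgroup fixing $o$. In this proof a point means a sequence of points at distance $O(2^{-w/2})$ from $o$.

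\medskip\noindent\emph{An invariant of polygons.}
Every element of $\Pi$ is the product of a half-turn about a point and an element of $\Pi_o$. So $\Pi_o$ normally generates $\Pi$, and $H_1(\Pi,\Pi_o)=0$. The identity of $\mathcal A:=H_2(\Pi,\Pi_o)$ therefore classifies a central extension of $\Pi$ by $\mathcal A$ with a splitting over $\Pi_o$.

By conjugating this splitting we get lifts $\hat R(A,\theta)$ of the rotations about all points by bounded angles. They are additive in $\theta$ and equivariant under conjugation. The element $\hat R(o,2\pi)$ is central, since the commutator with it is a homomorphism $\Pi\to\mathcal A$ which vanishes on $\Pi_o$. In particular it equals $\hat R(A,2\pi)$ for every $A$. By \eqref{tri} a triangle $\Delta$ has an invariant
$$v(\Delta):=\hat R(A_1,2\alpha_1)\hat R(A_2,2\alpha_2)\hat R(A_3,2\alpha_3)\hat R(o,-2\pi)\in\mathcal A\ .$$
It is preserved by $\Pi$ and commutes with $\sigma$. The boundary map $\mathcal A\to H_1(\Pi_o)=\Pi_o$ adds up the angles in this word. So up to sign it sends $v(\Delta)$ to the rotation by twice the area.

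Suppose that we cut $\Delta$ along a segment from a vertex to a point $A$ of the opposite side. Then $v$ is additive. Indeed, in the product of the two cyclically permuted words the two rotations about $A$ combine to $\hat R(A,2\pi)$. The two triangulations of a convex quadrilateral have a common refinement by such cuts. So $v$ extends to convex polygons with a fixed number of vertices, and it is additive under cuts along chords.

\medskip\noindent\emph{Halving a triangle.}
We use a classical dissection. Let $ABC$ be a triangle, let $M,N$ be the midpoints of $AB,AC$, and let $A',B',C'$ be the feet of the perpendiculars from $A,B,C$ to the line $MN$. Assume that $A'$ lies between $M$ and $N$. This holds if the angle at $A$ is a right angle. The half-turns about $M$ and $N$ carry $AA'M$ to $BB'M$ and $AA'N$ to $CC'N$. So $ABC$ has the same area and the same invariant as the Saccheri quadrilateral $BB'C'C$.

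We can reverse this construction with $A'$ moved to the midpoint of $B'C'$. The result is an isosceles triangle with base $BC$. The sum $|B'M|+|NC'|$ is unchanged, and the distances $|BM|$ and $|CN|$ are the same convex function of $|B'M|$ and $|NC'|$. So $|AB|+|AC|$ does not increase. For a right angle at $A$ we have $|AB|^2+|AC|^2\le|BC|^2$. In this case the legs of the isosceles triangle have length at most $|BC|/\sqrt2$.

Let $\Delta_0$ be an isosceles triangle of area $\pi/2$. We cut $\Delta_w$ along its axis and apply the construction to one of the two right triangles. We let $\Delta_{w+1}$ be the result, placed with a vertex at $o$. Then $\Delta_w$ has area $2^{-w-1}\pi$ and diameter $O(2^{-w/2})$. The other half of $\Delta_w$ gives the mirror image of $\Delta_{w+1}$, which is directly congruent to $\Delta_{w+1}$. Hence $t:=v((\Delta_w)_w)$ satisfies
$$t=2\sigma t\ .$$

\medskip\noindent\emph{The class $y$.}
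Let $d:=\delta_{1/2}$, and let $\mathcal T\subset P_a(\nat)$ be the subgroup of translations. By \eqref{moebius} we can form
$$2\rho_{d/2,*}t-\rho_{d,*}t\in H_2(P_a[d](\nat),\mathcal T)\ .$$
Its boundary vanishes. So it lifts to a class $u\in H_2(P_a[d](\nat))$, which is unique modulo $H_2(\mathcal T)$. We set $y:=\tr(u\times T_d)$.

Every finitely generated subgroup of $\mathcal T$ lifts to $E_a(\nat)$, by means of the flow of a cut-off of $\partial_x$. So $\tr$ annihilates $H_3(\mathcal T)$, and $y$ does not depend on the lift $u$. Since $t=2\sigma t$, the class $2\sigma y$ is obtained by the same construction with $d(w+1)$ in place of $d(w)$. It is thus the image of $y$ under the dilation by $d(w+1)/d(w)$. Corollary \ref{affine} gives $2\sigma y=y$.

Finally, $\rho_{d/2}^*\beta_d=2\rho_d^*\beta_d$. By \eqref{transgr}, \eqref{shuffle} and \eqref{Fnonzero} we get for large $w$
$$\beta(y)_w=\pm3F(R(o,2^{-w}\pi))\ne0\ .\qedhere$$
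\end{proof}

\section{Periodic diffeomorphisms}\label{persec}

\subsection{Statement of the result}

We compare the $K$-theories of $P$ and $G$ with coefficients in an exterior power. We fix $k\ge1$.

\begin{ddd}
For $n\ge2$ and a presheaf $H$ of perfect groups on $\cW_0$ we set
$$\cK_n(H):=\mathop{\mathrm{colim}}_{m\to\infty}\,[\bM(\Lambda^kV_m,n),\bK(H)]_0\ .$$
We further set $\cK_n(G):=\mathrm{colim}_{a\to0}\cK_n(G_a)$, and similarly for $P$ and $E$.
\end{ddd}

The operator $\sigma$ acts on these three groups. The first extension in \eqref{extension} gives a boundary map $\partial:\cK_n(P)\to\cK_{n-1}(G)$ which commutes with $\sigma$.

\begin{theorem}\label{periodic}
For $n\ge3$ there is a $\sigma$-equivariant exact sequence
$$0\to\cK_n(G)\xrightarrow{\per}\cK_n(P)\xrightarrow{\partial}\cK_{n-1}(G)\to0\ ,$$
and it has a $\sigma$-equivariant splitting.
\end{theorem}

We will complete the proof in Subsection \ref{cutting}.

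\begin{rem}
This is an analogue for families of the Mather--Thurston theorem \cite{Thu74}, which relates compactly supported diffeomorphisms to a based loop space and periodic ones to a free loop space. Our proof needs the coefficients, because they can be multiplied by unbounded families of integers.
\end{rem}

\subsection{Summation}

We show that many translated copies of a class can be collected in one place.

\bigskip

Let $q\in\Q^I$ satisfy $\sup_i2^{-w(i)}|q_i|<\infty$. We define $\mu_q:\Lambda^kV_{m+1}(I)\to\Lambda^kV_m(I)$ by
$$\mu_q(s_1\wedge\dots\wedge s_k):=\frac1k\sum_{j=1}^ks_1\wedge\dots\wedge qs_j\wedge\dots\wedge s_k\ .$$
This map is additive in $q$, and $\mu_1$ is induced by the inclusion. If $q$ is a function of the weight, then precomposition gives an operator $\mu_q$ on $\cK_n(H)$. These operators commute with each other and with homomorphisms of groups.

Our presheaves of groups do not change if we remove the indices of weight less than $w_0$. So maps into $\bK(H)$ are determined by their restrictions to weighted sets with $w\ge w_0$. Functions of the weight therefore have to be specified for large $w$ only.

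Let $\kappa\ge2$ be an integer-valued function of the weight. We define
$$I_\kappa:=\{(i,j)\mid i\in I,\ 0\le j<\kappa(w(i))\}\ ,\qquad w(i,j):=w(i)\ .$$

\begin{lem}\label{sum}
Let $H$ be a presheaf of perfect groups on $\cW_0$ which sends finite disjoint unions to products. Let $H'$ be $G_a$ or $P_a$, let $\phi:H\to H'$ be a homomorphism, and let $d$ be a function of the weight. Assume:
\begin{enumerate}
\item The factors of
$$\Psi(h)_i:=\prod_{0\le j<\kappa}T_{jd}\,\phi(h)_{i,j}\,T_{-jd}$$
are supported in disjoint sets independent of $h$, and this formula defines a homomorphism $\Psi:H(I_\kappa)\to H'(I)$.
\item On the image of $\Psi$ the conjugation by $T_d$ is the conjugation by an element of $H'(\nat)$.
\end{enumerate}
Let $\pr:I_\kappa\to I$ be the projection. If $\kappa q=O(2^w)$, then on $\cK_n(H)$ we have
$$(\Psi\circ\pr^*)_*\,\mu_q=\phi_*\,\mu_{\kappa q}\ .$$
\end{lem}
\begin{proof}
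Let $x\in\cK_n(H)$, and let $r=O(2^w)$ be a rational function of $w$ and $j$. We evaluate $x$ on $I_\kappa$ and precompose with $\mu_r\circ\pr^*$. This gives a class $x_r$ for the presheaf $I\mapsto H(I_\kappa)$, which is additive in $r$.

We take $r:=(\kappa-j)q$ and $r':=(\kappa-j-1)q$. Then $x_r-x_{r'}=\pr^*\mu_qx$. By Lemma \ref{formal} the class $\Psi_*x_r$ is the sum of the contribution of $j=0$, which is $\phi_*\mu_{\kappa q}x$, and the contribution of $1\le j<\kappa$. In $\Psi_*x_{r'}$ the index $j=\kappa-1$ contributes zero. Conjugation by $T_d$ carries the contribution of $0\le j<\kappa-1$ to $\Psi_*x_{r'}$ into that of $1\le j<\kappa$ to $\Psi_*x_r$. So these two terms cancel in the difference.
\end{proof}

We record three consequences for $H=G_b$, omitting the lower star. Let $d$ and $d'=\kappa d$ be periods for $G_b$. The choice $\phi=\per_{d'}$ gives
\begin{equation}\label{perchange}
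\per_d\,\mu_q=\per_{d'}\,\mu_{\kappa q}\ .
\end{equation}
Let $S_{\kappa,d}(g):=\prod_{0\le j<\kappa}T_{jd}gT_{-jd}$. If $\phi$ is the inclusion, then we get
\begin{equation}\label{block}
S_{\kappa,d}\,\mu_q=\mu_{\kappa q}
\end{equation}
as maps to $\cK_n(G_a)$, provided that $a<b$ and $d'=O(\delta_c)$ for some $c>a$. For $a<b$ we can take $d=\delta_b$ and $\kappa=1/\delta_a$. Applying \eqref{block} with $q=\delta_a$ and with $q=1$ we obtain
\begin{equation}\label{invert}
\mu_{1/\delta_a}\,\mu_{\delta_a}x=x\quad\text{in }\cK_n(G_a)\ ,\qquad x\in\cK_n(G_b)\ .
\end{equation}

\begin{ddd}
We define $\per:\cK_n(G)\to\cK_n(P)$ by
$$\per(x):=\per_d(\mu_dx)\ ,$$
where $x\in\cK_n(G_b)$ and $d$ is a period for $G_b$.
\end{ddd}

Any two periods have a common multiple $\delta_c$. So by \eqref{perchange} this does not depend on $d$. The operator $\sigma$ replaces $d(w)$ by the period $d(w+1)$. Hence $\per$ commutes with $\sigma$.

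\subsection{Cutting and proof of Theorem \ref{periodic}}\label{cutting}

We check exactness at the three places and then construct the splitting.

\medskip\noindent\emph{The map $\partial$ is surjective.}
We have $\per_d^+(g)=g\cdot T_d\,\per_d^+(g)\,T_{-d}$. In this formula $T_d$ can be replaced by a cut-off in $E_a(\nat)$. By Lemma \ref{formal} the maps $\cK_j(G)\to\cK_j(E)$ vanish for all $j\ge2$. We get an exact sequence
\begin{equation}\label{short}
0\to\cK_n(E)\to\cK_n(P)\xrightarrow{\partial}\cK_{n-1}(G)\to0\ .
\end{equation}
Since $\per_d$ lifts to $\per_d^+$, we also have $\partial\circ\per=0$.

\medskip\noindent\emph{The map $\per$ is injective.}
Let $x\in\cK_n(G_b)$ satisfy $\per(x)=0$, and set $d:=\delta_b$. By \eqref{short} we have $\per_d^+(\mu_dx)=0$ in $\cK_n(E_a)$ for some $a<b$. We write $d':=\delta_a=\kappa d$ and choose $a'<a$. All elements of $P_a$ commute with $T_{d'}$. So we have a homomorphism
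$$E_a\to E_{a'}\times_{P_{a'}}E_{a'}\ ,\qquad e\mapsto(e,T_{d'}eT_{-d'})\ .$$
The target is an extension of $E_{a'}$ by $G_{a'}\times\{1\}$ which is split by the diagonal. Its group $\cK_n$ is therefore $\cK_n(G_{a'})\oplus\cK_n(E_{a'})$.

The image of $\per_d^+(g)$ is the commuting product of $(S_{\kappa,d}(g),1)$ and a diagonal element. Taking the first summand we get $S_{\kappa,d}\,\mu_dx=0$. By \eqref{block} this means $\mu_{d'}x=0$ in $\cK_n(G)$. By \eqref{invert} we conclude that $x=0$ in $\cK_n(G)$.

\medskip\noindent\emph{Exactness in the middle.}
We consider $C_b:=E_b\times_{P_b}E_b^-$, which is an extension of $P_b$ by $G_b\times G_b$. We denote its boundary map by $(\partial,\partial^-)$. Given $b$, we choose $b>b_1>b_2>b_3$ and set
$$d:=\delta_b\ ,\qquad\ell:=\delta_{b_1}\ ,\qquad\ell':=\delta_{b_3}\ .$$
Let $(e,e^-)\in C_b$ have the image $p\in P_b$. The transitions of $e$ and $e^-$ between $\id$ and $p$ take place within distance $o(d)$ of the origin, and all displacements are $o(d)$. So we can define two homomorphisms on $C_b$ by
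$$\mathrm{gap}(e,e^-):=\begin{cases}e^-&\text{on }(-\infty,d/2]\\T_deT_{-d}&\text{on }[d/2,\infty)\ ,\end{cases}$$
$$\mathrm{blk}(e,e^-):=\begin{cases}T_deT_{-d}&\text{on }(-\infty,\ell/2]\\T_\ell e^-T_{-\ell}&\text{on }[\ell/2,\infty)\ .\end{cases}$$
The first family is the identity near $d/2$ and equals $p$ outside $[-d,2d]$. It belongs to the subgroup $G_{b_1}\rtimes P_{b_1}$ of $D_{b_1}$. The second equals $p$ near $\ell/2$ and is supported in $(d/2,\ell+d/2)$. It belongs to $G_{b_2}$.

On $G_b\times G_b$ the homomorphism $\mathrm{blk}$ is the product of two translates with disjoint supports. By Corollary \ref{affine} it induces the sum map. Since the image of the boundary map vanishes in $\cK_{n-1}(C_b)$, we get $\partial+\partial^-=0$ in the colimit. Hence every $z\in\ker(\partial)$ lifts to a class $\tilde z\in\cK_n(C_b)$ for some $b$.

The semidirect product is a split extension. So $\mathrm{gap}_*\tilde z=x+z$ for some $x\in\cK_n(G_{b_1})$. Since $P_{b_1}$ commutes with $T_\ell$, we have a homomorphism
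$$G_{b_1}\rtimes P_{b_1}\to P_{b_2}\ ,\qquad gp\mapsto\per_\ell(g)\,p\ .$$
It sends $\mathrm{gap}(e,e^-)$ to the family obtained from $p$ by inserting a gap at every multiple of $\ell$. This is the product of the translates of $\mathrm{blk}(e,e^-)$ by $\ell\Z$. We denote this homomorphism $C_b\to P_{b_2}$ by $\mathrm{blk}_\ell$. Then
$$z=\mathrm{blk}_{\ell,*}\tilde z-\per_\ell(x)\ .$$

We now apply Lemma \ref{sum} to $H=C_b$ and $\phi=\per_{\ell'}\circ\mathrm{blk}$, with the step $\ell$, with $\kappa=\ell'/\ell$ and with $q=1$. In this case $\Psi\circ\pr^*=\mathrm{blk}_\ell$. Together with \eqref{perchange} we get
$$z=\per_{\ell'}(x')\ ,\qquad x':=\mu_\kappa(\mathrm{blk}_*\tilde z-x)\in\cK_n(G_{b_2})\ .$$
By \eqref{invert} we have $x'=\mu_{\ell'}\mu_{1/\ell'}x'$ in $\cK_n(G_{b_3})$. Since $\ell'$ is a period for $G_{b_3}$, this gives $z=\per(\mu_{1/\ell'}x')$.

\medskip\noindent\emph{The splitting.}
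The conjugation $\dil$ by $x\mapsto2x$ is an automorphism of the extensions \eqref{extension} over $\cW$. So it commutes with $\sigma$ and $\partial$. By Corollary \ref{affine} it acts trivially on $\cK_*(G)$. We calculate
$$2\,\dil(\per(x))=\per_{2d}(\mu_{2d}\,\dil\,x)=\per(x)\ .$$
Thus $2\,\dil-1$ vanishes on $\ker(\partial)$, and $\partial\circ(2\,\dil-1)=\partial$. This operator induces the required splitting.\qed

\section{The section}\label{section}

We first map the spaces $Z_k(V_m)$ to the $K$-theory of $P$ and then evaluate on a point.

\subsection{The bottom cell}

We use Proposition \ref{generator} to start the induction.

\begin{lem}\label{bottom}
There are $m$, $a$, a real number $\lambda\ne0$, and a map $u_1:\bM(V_m,3)\to\bK(P_a)$ over $\cW$ such that
$$V_m(I)\xrightarrow{u_{1,*}}K_3(P_a(I))\xrightarrow{\gv}\R^I/\R^\fin(I)$$
is induced by the multiplication by $\lambda$.
\end{lem}
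\begin{proof}
By Propositions \ref{extV} and \ref{complete} the class $y$ of Proposition \ref{generator} determines a morphism $V_1\to K_2(G_{1/4})$. We want to realize it by a map
$$x:\bM(V_1,2)\to\bK(G_{1/4})$$
over $\cW$. By \eqref{cohom} the obstructions belong to $\Ext^{n-1}(V_1,K_n(G_{1/4}))$ for $n\ge3$. These groups vanish.

By Example \ref{fin} the morphism $\beta\circ x_*$ is given by an additive map $\lambda_0:\R\to\R$. It is non-zero since $\beta(y)\ne0$. A homology class of $G_{1/4}(I)$ involves finitely many families, so its value under $\beta$ is bounded for large weights. We apply this to $I=[0,1]\times\nat$ with $w(t,n)=n$ and to the family $s_{t,n}=2^{-n}t$. We see that $\lambda_0$ is bounded on an interval. Hence it is the multiplication by a non-zero real number.

The class of $x$ in $\cK_2(G)$, formed with $k=1$, is $\sigma$-invariant. By Theorem \ref{periodic} it is the boundary of a $\sigma$-invariant element of $\cK_3(P)$. By \eqref{wang} this element comes from a map $u_1$ over $\cW$, if $m$ is large and $a$ is small. Up to sign, the boundary map on $K_3$ is the Hurewicz map followed by $\tr$. So the assertion follows from \eqref{transgr}.
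\end{proof}

\subsection{The higher cells}

We show that every obstruction vanishes after increasing $m$ and decreasing $a$.

\begin{lem}\label{higher}
Let $k\ge2$, and let $u_{k-1}:Z_{k-1}(V_m)\to\bK(P_a)$ be a map over $\cW$. There are $m'\ge m$ and $a'\le a$ such that the induced map $Z_{k-1}(V_{m'})\to\bK(P_{a'})$ extends to a map $u_k$ on $Z_k(V_{m'})$.
\end{lem}
\begin{proof}
By Propositions \ref{extV} and \ref{complete} and by \eqref{cohom}, the space of maps over $\cW$ from $\bM(\Lambda^kV_{m'},n)$ to any Postnikov stage of $\bK(G_{a'})$ is contractible. So the same holds for $\bK(G_{a'})$ itself. By \eqref{wang} the operator $1-\sigma$ is bijective on $\cK_n(G)$ for $n\ge4$. By Theorem \ref{periodic} it is bijective on $\cK_n(P)$ for $n\ge5$. Using \eqref{wang} again we get
$$\mathop{\mathrm{colim}}_{m',a'}\,[\bM(\Lambda^kV_{m'},3k-1),\bK(P_{a'})]=0\ .$$
Thus the composition of $u_{k-1}$ with the attaching map in \eqref{cells} becomes null-homotopic for suitable $m'$ and $a'$.
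\end{proof}

\subsection{Evaluation and proof of Theorem \ref{main}}

It remains to pass from germs of families to a single parameter.

\bigskip

We abbreviate $X:=\BG$ and consider the presheaves of simply connected spaces
$$X'(I):=X^I\ ,\qquad X''(I):=\mathop{\mathrm{colim}}_{w_0\to\infty}X^{\{i\,\mid\,w(i)\ge w_0\}}\ .$$
The map $B\Diff_+(\R)\to X$ induces maps $BP_a\to X''$. They factorize over maps $\bK(P_a)\to X''$, compatibly in $a$. By Lemmas \ref{bottom} and \ref{higher} we get integers $m_1\le m_2\le\dots$ and maps
$$Z_k(V_{m_k})\to X''$$
over $\cW$. Consecutive maps agree up to homotopy on $Z_{k-1}(V_{m_k})$.

The map $X'\to X''$ is surjective on $\pi_n$ with kernel $\pi_n(X)^\fin$. By Example \ref{fin} and \eqref{cells} the reduced cohomology of $Z_k(V_m)$ with these coefficients vanishes. So every map $Z_k(V_m)\to X''$ has a lift to $X'$ which is unique up to homotopy.

We evaluate the lifts on the point of weight zero. We obtain maps $Z_k(\R)\to X$ which are compatible up to homotopy, and hence a map
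$$s':K(\R,3)\simeq\mathop{\mathrm{colim}}_kZ_k(\R)\to X\ .$$
By Lemma \ref{bottom} and the uniqueness in Example \ref{fin}, the composition $\gv\circ s'$ induces the multiplication by $\lambda$ on $\pi_3$. We let $s$ be the composition of $s'$ with the self-map of $K(\R,3)$ given by $\lambda^{-1}$. Then $\gv\circ s\simeq\id$.\qed

\section{Consequences}\label{conseq}

In this section we translate Theorem \ref{main} into statements about foliations and diffeomorphism groups.

\bigskip

Let $M$ be a closed manifold of dimension at least three with a cooriented hyperplane field $\xi$. Thurston's existence theorem \cite{Thu76} states that every map $M\to\BG$ is homotopic to the classifying map of a smooth foliation whose tangent field is homotopic to $\xi$. We apply this to maps which factorize over $s$.

\begin{kor}\label{realize}
For every class $c\in H^3(M;\R)$ there exists a smooth cooriented foliation of codimension one on $M$ whose tangent field is homotopic to $\xi$ and whose Godbillon--Vey class is $c$.
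\end{kor}

\begin{ex}
If $M$ is connected, then $\xi$ exists if and only if $\chi(M)=0$. So for every $k\ge1$ all tuples in $\R^k$ occur as the Godbillon--Vey periods of foliations of $(S^3)^k$. Similarly, all classes in $H^3(T^n;\R)$ occur on the torus.
\end{ex}

Let $\mathcal L$ denote the free loop space. By \cite{Seg78} and \cite{Thu74} there are homology equivalences
$$B\Diff_+(\R)\to\BG\ ,\qquad B\widetilde{\Diff}_+(S^1)\to\mathcal L\BG\ ,$$
$$B\Diff_+(S^1)\to(\mathcal L\BG)_{hS^1}\ ,$$
see also \cite{KMM23}. Retracts are preserved by the functors $\mathcal L$ and $(\mathcal L-)_{hS^1}$.

\begin{kor}
The integral homologies of the discrete groups $\Diff_+(\R)$, $\widetilde{\Diff}_+(S^1)$ and $\Diff_+(S^1)$ contain those of
$$K(\R,3)\ ,\qquad K(\R,2)\times K(\R,3)\ ,\qquad(\mathcal LK(\R,3))_{hS^1}\ ,$$
respectively, as direct summands.
\end{kor}

\begin{rem}
Our argument constructs maps into $\BG$ and gives no information about the homotopy fibre of $\gv$. It therefore does not answer the following classical question.
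\end{rem}

\begin{prob}
Is the section $s:K(\R,3)\to\BG$ a weak equivalence?
\end{prob}

\end{document}
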